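\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\Delta}
\renewcommand{\a}{\alpha}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{\Large\textbf{Prescribing the Higher Order $Q$-Curvatures\\ on Arbitrary Closed Manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize
\noindent{\bf Abstract.}
We prove that on every closed manifold of dimension $n\geq5$, and for every order $2k$ with $4\leq 2k\leq n$, every smooth function is the $Q$-curvature of order $2k$ of a Riemannian metric. This includes the Paneitz curvature and Branson's critical $Q$-curvature. The metric can be chosen so that its distance function is arbitrarily close to that of any given metric.
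}

\section{Introduction and the Main Results}

Let $(M,g)$ be a Riemannian $n$-manifold and let $2k\leq n$. Graham, Jenne, Mason and Sparling \cite{GJMS} constructed a conformally covariant operator $P_g$ with leading part $(-\D_g)^k$, and Branson \cite{Br} attached to it a scalar invariant $Q_g$, the $Q$-curvature of order $2k$. Setting
$$\a=\frac n2-k,$$
one has $P_g1=\a Q_g$ and $P_{\omega^2g}u=\omega^{-\a-2k}P_g(\omega^\a u)$. For $k=1$, $Q_g$ is the trace $J$ of the Schouten tensor $A$, a multiple of the scalar curvature. For $k=2$, $P_g$ is the Paneitz operator and
$$Q_g=-\D J-2|A|^2+\frac n2J^2$$
is the Paneitz curvature. If $n>2k$, the metric $u^{2/\a}g$ has $Q$-curvature $f$ exactly when
\begin{equation}\label{e:1}
P_gu=\a f u^{\frac{n+2k}{n-2k}},\qquad u>0\quad\mbox{in }M.
\end{equation}

The basic problem is to decide which functions are $Q$-curvatures. Ben Ayed and El Mehdi \cite{BE} solved \eqref{e:1} for $k=2$ on the round spheres $S^5$ and $S^6$, under assumptions on the critical points of $f$. Some assumption is needed there, because of obstructions of Kazdan--Warner type. On other manifolds, Gursky--Malchiodi \cite{GM} and Hang--Yang \cite{HY} found metrics of constant positive Paneitz curvature in certain conformal classes of positive Yamabe invariant. One is led to ask which obstructions come from the choice of a conformal class, and which come from the manifold.

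For the scalar curvature, Kazdan and Warner \cite{KW} showed that the answer depends on whether $M$ carries a metric of positive or zero scalar curvature, and this is a strong topological restriction. For the $Q$-curvature, the known results suggest a similar picture. Following Chang, Gursky and Yang \cite{CGY}, Lin and Yuan \cite{LY} prescribed the Paneitz curvature on manifolds that carry a suitably nondegenerate metric with $Q=0$. Cruz and Cruz \cite{CC} obtained related results starting from a metric with constant $Q$. In the opposite direction, a metric on a torus with nonnegative Paneitz curvature is flat if it is $C^2$-close to a flat metric, or locally conformally flat, or four-dimensional \cite{LY}. Local results for invariants of higher order are given in \cite{CLY}. There is also a fourth order positive energy theorem, which assumes a positive Yamabe invariant \cite{ALL}. On open four-manifolds, positive $Q$-curvature is unobstructed \cite{Li}.

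We show that in dimension at least five a closed manifold imposes no obstruction at all.

\begin{thm}\label{t:1}
Let $n\geq5$ and $4\leq 2k\leq n$. Let $M$ be a closed connected $n$-manifold. Then every $f\in C^\infty(M)$ is the $Q$-curvature of order $2k$ of a smooth metric on $M$.

More precisely, for every metric $g_0$ on $M$ there are smooth metrics $g_i$ such that
$$Q_{g_i}=f,\qquad C^{-1}g_0\leq g_i\leq Cg_0,\qquad C=C(n,k),$$
$g_i\to g_0$ in $L^p$ for every $p<\infty$, and the distance functions of $g_i$ converge uniformly to that of $g_0$.
\end{thm}

\begin{rem}
In particular every such manifold, for instance the torus $T^n$, has a metric of constant positive $Q$-curvature. Among the pairs $(n,k)$ with $2k\leq n$ the range is optimal: $T^n$ has no metric with $Q>0$ if $k=1$ \cite{GrL} or if $(n,k)=(4,2)$ \cite{LY}. We do not treat the orders $2k>n$, which exist when $n$ is odd.
\end{rem}

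\begin{thm}\label{t:2}
Let $n\geq5$ and $4\leq2k\leq n$. There is a metric on $\R^n$ with $Q>0$ which differs from the Euclidean metric by $O(|x|^{2k-n-1/2})$, with the corresponding decay of derivatives. If $k$ is even and $n>2k$, there is also a metric on $\R^n$ which has $Q>0$ in an open ball and is Euclidean outside it.
\end{thm}

For $k=2$ these metrics have zero fourth order energy. Thus the rigidity statement of \cite{ALL} fails without its hypothesis on the Yamabe invariant. Our last result concerns the setting of \cite{BE}.

\begin{thm}\label{t:3}
Let $n>2k\geq4$, let $K\in C^\infty(S^n)$ be arbitrary, and let $B\subset S^n$ be a nonempty open set. There are metrics $g$, equal to the round metric outside $B$ and arbitrarily $C^{k-1}$-close to it, for which \eqref{e:1} has a solution with $f=K$.
\end{thm}

The overall plan is the one used by Lohkamp \cite{Lo1,Lo2} for negative Ricci and scalar curvature: one builds a model on $\R^n$ and inserts many small copies of it into $M$. Here this makes $Q$ large and positive. We then lower $Q$ to exactly $f$ by rapid oscillations, in the spirit of Nash's corrugations.

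The main difficulty is to find the model, which does not exist for $k=1$. For $n>2k$ we obtain it from a metric on the sphere for which the strong maximum principle for $P_g$ fails. (A failure of this principle for $k=3$ was found in \cite{GLW}.) Several ingredients are borrowed from other contexts. Hyperbolic structures on link complements were used in this spirit by Brooks \cite{Bro}. The Einstein metrics \eqref{e:bh} are those used by Fine and Premoselli \cite{FP}. Surgery on a short circle by means of the Schwarzschild metric is due to Anderson \cite{An}.

Section 2 collects the properties of $P_g$ that we need, and Section 3 constructs the models. In Section 4 we raise and lower the curvature. The theorems are proved in Section 5, and two computations are left to the Appendix.

\section{Preliminary Tools}

From now on $n\geq5$ and $4\leq2k\leq n$. We write $g_E$ for the Euclidean metric and $c,C$ for positive constants. A function $v$ is \emph{admissible} if $1+\a v>0$. We then set $E(v)=(1+\a v)^{1/\a}$ if $\a>0$, and $E(v)=e^v$ if $\a=0$. In both cases
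\begin{equation}\label{e:conf}
P_gv+Q_g=E(v)^{\a+2k}\,Q_{E(v)^2g}.
\end{equation}
We use the following known facts.

\medskip\noindent
{\bf (P1)} \cite{GJMS,GZ} The operator $P_g$ is formally self-adjoint. In coordinates, $P_gu$ is a finite sum of terms $a(g)\,\partial^{j_1}g\cdots\partial^{j_r}g\,\partial^ju$, with $a$ smooth and $j_1+\dots+j_r+j=2k$. The same is true of $Q_g$, without the factor $\partial^ju$.

\medskip\noindent
{\bf (P2)} \cite{Go,FG2} If $Ric_g=\lambda(n-1)g$, then
$$P_g=\prod_{j=1}^k(-\D+\lambda c_j),\qquad c_j=\Big(\frac n2+j-1\Big)\Big(\frac n2-j\Big).$$

\noindent
{\bf (P3)} \cite{GZ,FG1,FG2} Let $x^{-2}(dx^2+g_x)$, with $g_x=g-x^2A+\cdots$, be the formal even solution of $Ric=-n$. Put $D=x\partial_x$ and $\ell=\frac12\log(\det g_x/\det g)=\sum_{j\geq1}\ell_jx^{2j}$. Given $v$, there is a unique $G=v+\sum_{j=1}^{k-1}v_jx^{2j}$ such that
$$D^2G-2kDG+D\ell\,(DG+\a G+1)+x^2\D_{g_x}G=x^{2k}\Theta+o(x^{2k})$$
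for some function $\Theta$, and then $P_gv+Q_g=(-1)^k4^{k-1}((k-1)!)^2\,\Theta$.

\medskip
On $\R^q\setminus\{0\}$ we have
\begin{equation}\label{e:b}
(-\D)^k|z|^\gamma=b_q(\gamma)|z|^{\gamma-2k},\qquad b_q(\gamma)=\prod_{j=0}^{k-1}(2j-\gamma)(\gamma+q-2-2j).
\end{equation}
The next lemma is a special case of the formulas of Case and Malchiodi \cite{CM}.

\begin{lem}\label{l:prod}
Let $(X^m,g_X)$ satisfy $Ric=-(m-1)g_X$, let $q=n-m+1\geq1$, and give $X\times S^{q-1}$ the product metric. On functions of $X$ we have $P=\mathsf p(-\D_X)$, where $\mathsf p$ is the polynomial determined by
$$\mathsf p\big(\sigma(m-1-\sigma)\big)=b_q(\sigma-\a).$$
If $n=2k$, then $Q=2^{k-1}(k-1)!\prod_{j=0}^{k-1}(q-2-2j)$.
\end{lem}

\begin{proof}
Here $g_x=(1+x^2/4)^2g_X+(1-x^2/4)^2g_{S^{q-1}}$. By (P3), $P$ acts as a polynomial in $\D_X$ and $Q$ is a constant, and both depend only on $m,n,k$. So we may take $X=\mathbb H^m$. The product is then $\R^{m-1}\times(\R^q\setminus\{0\})$ with the metric $|z|^{-2}g_E$. The function $|z|^\sigma$ has eigenvalue $\sigma(m-1-\sigma)$ for $-\D_X$, and eigenvalue $b_q(\sigma-\a)$ for $P$. If $n=2k$, then $Q=|z|^n(-\D)^k(-\log|z|)=-b_q'(0)$.
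\end{proof}

We write $T=O^*(|z|^\gamma)$ if $|\partial^jT|\leq C|z|^{\gamma-j}$ for $0\leq j\leq2k$.

\begin{lem}\label{l:cut}
Let $Z$ be a closed manifold, possibly a point, and let $g_*=g_Z+|dz|^2$ on $Z\times\R^q$. Suppose that, for small $z\neq0$,
$$g-g_*=O^*(|z|^s),\qquad u=O^*(|z|^\gamma),\qquad P_gu\geq c|z|^{\gamma'-2k},$$
where $s>0$ and $\gamma'<\gamma+s$. Then $g$ can be changed in an arbitrarily small neighborhood of $\{z=0\}$ so that $g=g_*$ near $\{z=0\}$, and the inequality persists with a smaller $c$. In the same way one can delete, near $\{z=0\}$, any summand of $u$ which is $O^*(|z|^{\gamma''})$ with $\gamma''>\gamma'$.
\end{lem}

\begin{proof}
Multiplication by a cutoff $\chi(|z|/r)$ preserves $O^*$ bounds, uniformly in $r$. By (P1), cutting off $g-g_*$ changes $P_gu$ by $O(|z|^{\gamma+s-2k})$, and cutting off the summand changes it by $O(|z|^{\gamma''-2k})$. It suffices to take $r$ small.
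\end{proof}

Set $\mu=2\a+\frac12$. Exactly one factor of $b_n(-\mu)$ is negative, so
\begin{equation}\label{e:mu}
(-\D)^k\big(-|x|^{-\mu}\big)=|b_n(-\mu)|\,|x|^{-n-1/2}>0\quad\mbox{on }\R^n\setminus\{0\}.
\end{equation}
A \emph{model} is a pair $(h,v)$ of a smooth metric and a smooth admissible function on $\R^n$ such that, for some $\kappa>0$,
$$P_hv+Q_h>0\ \mbox{ on }\R^n,\qquad h=g_E\ \mbox{ and }\ v=-\kappa|x|^{-\mu}\ \mbox{ for }|x|\geq\tfrac12 .$$

\begin{lem}\label{l:norm}
Let $h$ be a metric on $\R^n$ equal to $g_E$ outside a ball $B$ centered at $0$. Let $v_0$ be smooth and admissible, with $v_0=O^*(|x|^{-2\a-1})$ at infinity. If $P_hv_0+Q_h$ is nonnegative on $\R^n$ and positive on $\overline B$, then a model exists.
\end{lem}

\begin{proof}
Let $\zeta$ be smooth, zero near $0$ and one outside $B$. For small $\kappa$, the function $v=v_0-\kappa\zeta|x|^{-\mu}$ is admissible, and $P_hv+Q_h\geq c(1+|x|)^{-n-1/2}$ by \eqref{e:mu}. Cutting off $v_0$ on $R\leq|x|\leq2R$ produces an error $O(R^{-n-1})$, which is harmless for large $R$. A dilation finishes the proof.
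\end{proof}

\section{Construction of the Models}

This section is devoted to the following result.

\begin{pro}\label{p:model}
A model exists whenever $n\geq5$ and $4\leq2k\leq n$.
\end{pro}

Subsections 3.2 and 3.3 cover all cases. We begin with a shorter construction, which suffices for the Paneitz curvature and gives compact support.

\subsection{Even $k$ and $n>2k$}

\begin{lem}\label{l:even}
Let $k$ be even and $n>2k$. There are a metric $h$ on $\R^n$, Euclidean outside $B_1$, and a smooth $v_0\geq0$, vanishing outside $B_2$, such that $P_hv_0+Q_h>0$ in $B_2$.
\end{lem}

\begin{proof}
The thrice punctured sphere and the figure-eight knot complement are open subsets of $\R^2$ and $\R^3$ which carry complete hyperbolic metrics of finite volume. Let $X=X_1\times\dots\times X_r\subset\R^n$ be an $n$-dimensional product of such manifolds, each scaled to have Ricci curvature $-(n-1)$. By (P2), $P=\prod_j(\D+c_j)$ on $X$, with all $c_j>0$. Fix $\tau>0$ with $r\tau<\min c_j$.

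We claim that there is $w_i\in C_c^\infty(X_i)$, $w_i\not\equiv0$, with $(\D_i+\tau)^jw_i\geq0$ for $0\leq j\leq k$. Let $\zeta(s)\geq0$ be smooth, zero for $s\leq0$ and one for $s\geq1$. Let $W$ be the solution of $(\partial_s+1)^{2k}W=\zeta$ which vanishes for $s\leq0$. Then $(\partial_s+1)^jW\geq0$ for $0\leq j\leq2k$, and $W-1\to0$ with all derivatives as $s\to+\infty$. Hence we can make $W$ equal to $1$ for large $s$ and keep these inequalities.

On a cusp of $X_i$, let $s$ be the arclength parameter, tending to $-\infty$ at the end. On functions of $s$ we have $\D_i=\partial_s^2+b\,\partial_s$ with $b>0$, so
$$\D_i+\tau=(\partial_s+\eta)^2+(b-2\eta)(\partial_s+\eta)+(\tau+\eta^2-b\eta).$$
The coefficients are positive for small $\eta>0$. We take $w_i$ to be a translate of $W(\eta s)$ on each cusp, and $1$ elsewhere. This proves the claim.

Now $P$ is a polynomial with positive coefficients in the commuting operators $\D_i+\tau$. Therefore $w=\prod w_i$ satisfies $Pw\geq cw\geq0$. Place $X$ in $\R^n$ so that $w(0)>0$ and ${\rm supp}\,w\subset B_1$. Let $h$ be equal to the metric of $X$ near ${\rm supp}\,w$ and to $g_E$ outside $B_1$.

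Put $t=4-|x|^2$ and $\varphi=e^{-N/t}$ in $B_2$, extended by zero. Since $k$ is even,
$$P_h\varphi=(N/t^2)^{2k}\big(|dt|_h^{2k}+O(1/N)\big)\varphi\quad\mbox{in }B_2.$$
For large $N$ this is positive outside a small closed ball around $0$ on which $w>0$. Thus $P_h(\varphi+A_1w)>0$ in $B_2$ for large $A_1$. As $Q_h$ vanishes outside $B_1$, we can take $v_0=A_2(\varphi+A_1w)$ with $A_2$ large.
\end{proof}

By Lemma \ref{l:norm}, this gives a model.

\subsection{Arbitrary $k$ and $n>2k$}

\begin{pro}\label{p:smp}
Let $n>2k$. There are a smooth metric $h$ and a smooth function $u$ on $S^n$ such that $P_hu>0$ everywhere and $\min u=0$.
\end{pro}

In this subsection we set
$$q=2k-2,\qquad m=n-2k+3\geq4.$$
Then $n=m+q-1$ and $(m-1)/2=\a+1$. By \eqref{e:b},
\begin{equation}\label{e:window}
b_q(\gamma)>0\quad\mbox{for }2<\gamma<4.
\end{equation}
We denote by $\lambda_0$ the bottom of the $L^2$ spectrum of $-\D$. In view of Lemma \ref{l:prod} and \eqref{e:window}, we look for an almost Einstein $m$-manifold of simple topology with $\lambda_0<(m-1)^2/4-1$.

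Recall that $X$ is asymptotically hyperbolic if it is the interior of a compact manifold $\overline X$, and $g_X=x^{-2}(dx^2+h_x)$ near $\partial X$, where $x$ is a defining function and $h_x$ is smooth up to $x=0$.

\begin{lem}\label{l:X}
There is a constant $C$ with the following property. For every small $\e>0$ there are an asymptotically hyperbolic $m$-manifold $X$, a number $\gamma\in(2,3]$, and a smooth function $\phi>0$ on $X$ such that:
\begin{itemize}
\item[(a)] $|\nabla^j\phi|\leq C\phi$ for $j\leq2k+1$, and $P\phi\geq\phi/C$ on $X\times S^{q-1}$;
\item[(b)] $x^{-\a-\gamma}\phi$ lies between two positive constants near $\partial X$;
\item[(c)] if $m\geq6$, then $\overline X$ is a ball. If $m\in\{4,5\}$, then $\overline X$ is a ball with $m-2$ one-handles, and for each handle there is a closed geodesic of length $\e$ which runs once over it and misses the others. These geodesics have trivial holonomy, and they have disjoint embedded tubes of radius $1$ in which the metric is hyperbolic.
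\end{itemize}
\end{lem}

\begin{proof}
{\bf Step 1. A hyperbolic manifold of dimension $m-2$.}
If $m\geq6$, let $Y_\e=Y_0=\mathbb H^{m-2}$.

If $m\in\{4,5\}$, consider the symmetric region in $\mathbb H^{m-2}$ bounded by $m-1$ hyperplanes at mutual distance $\e/2$, and let $Y_\e$ be its double. It is convex cocompact. Its compactification consists of two balls joined by $m-1$ handles, that is, of one ball with $m-2$ handles. The doubles of the common perpendiculars from the first hyperplane to the others are closed geodesics of length $\e$, one for each of these $m-2$ handles. Each corresponds to a product of two reflections, so its holonomy is trivial. As $\e\to0$, $Y_\e$ converges smoothly on compact sets to the double $Y_0$ of a region bounded by mutually tangent hyperplanes, and the short geodesics escape to infinity.

In all cases we claim that
\begin{equation}\label{e:Y}
\frac{m-1}4+\frac{m-1}{m-3}\,\lambda_0(Y_0)<\frac{(m-1)^2}4-1 .
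\end{equation}
For $m\geq6$ the left side is $(m-1)(m-2)/4$, and \eqref{e:Y} holds. For $m=4$, $Y_0$ is the thrice punctured sphere, so $\lambda_0(Y_0)=0$. For $m=5$ we need $\lambda_0(Y_0)<1$. Here $Y_0$ is geometrically finite and its limit set is the Apollonian gasket, whose Hausdorff dimension $d$ exceeds $1$ \cite{Hir}. By Sullivan's formula \cite{Su}, $\lambda_0(Y_0)=d(2-d)<1$.

\medskip\noindent
{\bf Step 2. Einstein metrics on $\R^2\times Y$.}
Let $Y$ be any of these manifolds, and let $a_*=\sqrt{(m-3)/(m-1)}$. For $a_*<a\leq1$ put
$$V_a(r)=r^2-1+(1-a^2)(a/r)^{m-3}.$$
Then $V_a(a)=0$, $V_a'(a)>0$, and $V_a>0$ on $(a,\infty)$. Let $r_a(t)$ solve $r''=V_a'(r)/2$, $r(0)=a$, $r'(0)=0$, and set $f_a=r_a'/r_a''(0)$. With polar coordinates $(t,\vartheta)$ on $\R^2$, the metric
\begin{equation}\label{e:bh}
g_a=dt^2+f_a(t)^2d\vartheta^2+r_a(t)^2g_Y
\end{equation}
is smooth. It is the standard Einstein metric $V_a^{-1}dr^2+{\rm const}\cdot V_a\,d\vartheta^2+r^2g_Y$, with $Ric=-(m-1)g_a$ (see \cite{FP}). For $a=1$ it is hyperbolic. Since $dt=V_a^{-1/2}dr$, the functions $e^{-t}r_a$ and $e^{-t}f_a$ are smooth and positive in the variables $(a,e^{-t})$ near $e^{-t}=0$.

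We have $f_a''=\frac12V_a''(r_a)f_a$, $V_{a_*}'(a_*)=0$ and $V_{a_*}''(a_*)=2(m-1)$. Hence, as $a\to a_*$, the metric $g_a$ converges on compact sets to the product of a plane of curvature $-(m-1)$ with $a_*^2g_Y$. For $Y=Y_0$, the number $\lambda_0$ of this product is the left side of \eqref{e:Y}. We can therefore fix $a_0\in(a_*,1)$, $\nu_0\in(1,2)$, a compact set $K\subset Y_0$, and a function with compact support in $\R^2\times K$ whose Rayleigh quotient for $g_{a_0}$ is less than $(m-1)^2/4-\nu_0^2$.

\medskip\noindent
{\bf Step 3. Slow variation of $a$.}
Given $\eta>0$, choose a smooth function $a:Y_0\to[a_0,1]$, equal to $a_0$ on $K$ and to $1$ outside a compact set, with $|\nabla^ja|<\eta$ for $1\leq j\leq2k+3$. It is obtained by mollifying, on the universal cover, a slowly varying function of the distance to $K$. For $\e$ small depending on $\eta$, we transfer $a$ to $Y_\e$. Let
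$$X=\R^2\times Y_\e,\qquad g_X=dt^2+f_{a(y)}(t)^2d\vartheta^2+r_{a(y)}(t)^2g_{Y_\e}.$$

This metric differs from the convex cocompact hyperbolic metric $g_1$ only over a compact subset of $Y_\e$. There $e^{-t}$ is a defining function, and $e^{-2t}g_X$ extends smoothly to the boundary. Thus $X$ is asymptotically hyperbolic. The short geodesics lie far inside $\{a=1\}$, so (c) follows from Step 1 and the Margulis lemma.

On the universal cover, the metrics $g_a$ with $a_0\leq a\leq1$ have uniformly bounded geometry. The $a$-derivatives of $\log r_a$ and $\log f_a$ are bounded, together with their derivatives. Consequently, on each unit ball of the cover, $g_X$ is within $O(\eta)$ in $C^{2k+3}$ of one of the Einstein metrics $g_a$.

\medskip\noindent
{\bf Step 4. The function $\phi$.}
By Step 2, $\lambda_0(X)=(m-1)^2/4-\nu^2$ with $\nu\geq\nu_0$. If $m\leq5$, then $\nu\leq2$. If $m\geq6$, replace $a$ by $1+s(a-1)$ with $0\leq s\leq1$. The metrics depend continuously on $s$ in the bi-Lipschitz sense, and $s=0$ gives $\mathbb H^m$, so we can arrange that $\nu=\nu_0$. In all cases $\gamma:=1+\nu$ lies in $[1+\nu_0,3]$, and
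$$\lambda_0(X)=\sigma(m-1-\sigma),\qquad\sigma=\a+\gamma .$$

The essential spectrum of $X$ is $[(m-1)^2/4,\infty)$ \cite{Ma}. Hence $\lambda_0(X)$ has a positive $L^2$ eigenfunction $\phi$. The Harnack and Schauder estimates on the cover give $|\nabla^j\phi|\leq C\phi$ for $j\leq 2k+1$, with $C$ independent of $\eta$ and $\e$. By Lemma \ref{l:prod}, (P1) and Step 3,
$$P\phi=\big(b_q(\gamma)+O(\eta)\big)\phi .$$
By \eqref{e:window}, fixing $\eta$ small gives (a).

Finally, $-\D x^s=(s(m-1-s)+O(x))x^s$. So in a thin collar of $\partial X$, the functions $x^\sigma-x^{\sigma+1/2}$ and $x^\sigma+x^{\sigma+1/2}$ are respectively a supersolution and a subsolution of $-\D-\lambda_0$, and both lie in $H^1$. The Dirichlet spectrum of a thin collar lies above $\lambda_0$. The weak maximum principle now gives (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:smp}]
{\bf Step 1. Surgery on the short circles.}
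This step is needed only for $m\in\{4,5\}$. In $X\times S^{q-1}$ consider the product of one of the short geodesics with a point. It has a neighborhood $(\R/\e\mathbb Z)\times\{|y|<1\}$, $y\in\R^{n-1}$. There the coefficients of the metric depend only on $y$, are independent of $\e$, and differ from the flat ones by $O^*(|y|^2)$.

Normalize $\phi$ to have average $1$ on the circle $y=0$. By (a), $\phi$ differs from its average over the circles by $O(\e)$ in $C^{2k}$. Using a cutoff, we may thus assume that $\phi=\phi(y)$ for $|y|\leq\frac12$, and still $P\phi\geq c$.

Since $n-1\geq2k$, we have $b_{n-1}(\frac12)<0$. Subtract $\kappa\chi(y)|y|^{1/2}$ from $\phi$, where $\chi$ is a cutoff equal to $1$ near $0$ and $\kappa$ is small. The new function is positive and satisfies $P\phi\geq c|y|^{1/2-2k}$. By Lemma \ref{l:cut}, we may assume that
\begin{equation}\label{e:neck}
\mbox{the metric is flat and }\ \phi=1-\kappa|y|^{1/2}\quad\mbox{for }|y|\leq2r_0 .
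\end{equation}
Here $\kappa$ and the small number $r_0$ do not depend on $\e$.

Consider on $\R^2\times S^{n-2}$ the Ricci-flat Schwarzschild metric
$$g_S=U^{-1}dr^2+U\,ds^2+r^2g_{S^{n-2}},\qquad U=1-r^{3-n},\quad r\geq1,$$
where $s$ has period $4\pi/(n-3)$. By (P2), $P_{g_S}=(-\D)^k$. Put $w_0=r^{1/2-2k}$, and solve $-\D w_{j+1}=w_j$ for $0\leq j<k$ by
$$w_{j+1}'(r)=-\frac1{r^{n-2}U}\int_1^rw_j(\varrho)\varrho^{n-2}d\varrho,$$
choosing $w_{j+1}$ to vanish at infinity if $j+1<k$. These functions are smooth. Since $n>2k$, the integrals diverge as $r\to\infty$. By induction, $w_j$ is therefore asymptotic, with its derivatives, to the same multiple of $r^{1/2-2k+2j}$ as in flat space. Thus $w=|b_{n-1}(\frac12)|\,w_k$ satisfies
$$P_{g_S}w>0,\qquad w=-r^{1/2}(1+o(1)).$$

Let $\lambda=(n-3)\e/4\pi$ and $|y|=\lambda r$. On $\{|y|\leq2r_0\}$ the function $1+\kappa\lambda^{1/2}w$ is positive, and so is its image under $P_{\lambda^2g_S}$. As $\e\to0$, the pair $(\lambda^2g_S,\,1+\kappa\lambda^{1/2}w)$ converges in $C^{2k}$ on $\{r_0\leq|y|\leq2r_0\}$ to the pair \eqref{e:neck}. For small $\e$ we can therefore glue the two pairs by a cutoff, keeping $\phi>0$ and $P\phi>0$. We fix such an $\e$, undo the normalization of $\phi$, and do this for each short geodesic.

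\medskip\noindent
{\bf Step 2. Compactification.}
Near $Z=\partial X$ set $z=x\omega\in\R^q$, with $\omega\in S^{q-1}$. Adding $Z\times\{z=0\}$ compactifies $X\times S^{q-1}$ to $\partial(\overline X\times D^q)$. Step 1 changes this manifold by attaching two-handles to $\overline X\times D^q$. By (c) they cancel the one-handles, so the resulting manifold is $S^n$.

Extend $x$ to a positive function on $S^n\setminus Z$. Let $h$ be $x^2$ times our metric, and let $u=x^{-\a}\phi$. Near $Z$ we have $h=|dz|^2+h_{|z|}=|dz|^2+h_0+O^*(|z|)$. By (a), (b) and conformal covariance,
$$u=O^*(|z|^\gamma),\qquad P_hu\geq c|z|^{\gamma-2k}.$$
By Lemma \ref{l:cut} we may assume that $h$ is a product near $Z$, hence smooth on $S^n$. The function $u$ is continuous and nonnegative, and it vanishes on $Z$. Since $\gamma-2k>-q$, it lies in $W^{2k,1}$, and $F=P_hu$ is an integrable function with $c_0:=\inf F>0$.

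\medskip\noindent
{\bf Step 3. Smoothing of $u$.}
Choose a smooth $F_\delta$ with $c_0\leq F_\delta\leq F$, equal to $F$ outside $\{|z|<\delta\}$. Let $\mathcal G$ be the Green operator of $P_h$, so that $P_h\mathcal G=I-\Pi$, where $\Pi$ is the projection on $\ker P_h$. The kernel of $\mathcal G$ is $O(d^{2k-n})$. Since $\dim Z=n-2k+2$, its integrals over the slices $Z\times\{z\}$ are uniformly bounded. Hence
$$\|\mathcal G(F-F_\delta)\|_\infty+\|\Pi(F-F_\delta)\|_\infty\leq C\int_{|z|<\delta}|z|^{\gamma-2k}dz\to0\quad\mbox{as }\delta\to0 .$$
The function $u_\delta=u-\mathcal G(F-F_\delta)$ solves $P_hu_\delta=F_\delta+\Pi(F-F_\delta)$, so it is smooth. Moreover $P_hu_\delta\geq c_0/2$ for small $\delta$, and $\min u_\delta\to0$. Therefore $u_\delta-\min u_\delta$ has the required properties for small $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:model} for $n>2k$]
Take $h,u$ from Proposition \ref{p:smp}, and normal coordinates $y$ at a zero $p$ of $u$. Both $u$ and $h-g_E$ are $O^*(|y|^2)$. Since $b_n(3)>0$, adding to $u$ a small multiple of $\chi(y)|y|^3$ gives a function $u_1\geq0$ with $P_hu_1>0$ on $S^n\setminus\{p\}$ and $P_hu_1\geq c|y|^{3-2k}$ near $p$. By Lemma \ref{l:cut} we may assume that $h=g_E$ near $p$.

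Let $\Gamma>0$ be smooth on $S^n\setminus\{p\}$ and equal to $|y|^{-2\a}$ near $p$. Then $P_h\Gamma=0$ near $p$, so $P_h(\Gamma+A_1u_1)>0$ for large $A_1$. By the disc theorem, $x=y/|y|^2$ extends from a punctured neighborhood of $p$ to a diffeomorphism $S^n\setminus\{p\}\to\R^n$. The metric $\Gamma^{2/\a}h$ is Euclidean for large $|x|$, and
$$v_0=\frac{A_1u_1}{\a\Gamma}=O^*(|x|^{-2\a-2}).$$
By conformal covariance, Lemma \ref{l:norm} applies to this pair.
\end{proof}

\subsection{The case $n=2k$}

\begin{lem}\label{l:crit}
Let $n=2k\geq6$. There is a metric $h$ on $\R^n$, Euclidean outside a ball, with $\int Q_h\,dV_h>0$.
\end{lem}

\begin{proof}
If $n=6$, embed $S^3\times T^2\times\R$ as an open subset of $\R^6$. Choose a metric which is Euclidean at infinity and is the standard product on $S^3\times T^2\times[0,1]$. This product has $Q=24/25$ (see the Appendix). Stretching the interval makes $\int Q$ as large as we wish.

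Now let $n\geq8$. Let $H\subset\R^3$ be a handlebody of genus two with boundary $\Sigma$. There is an orientation preserving pseudo-Anosov map of $\Sigma$ which extends to $H$ \cite{FL}. Its mapping torus $Y$ is hyperbolic \cite{Th}, and cutting $Y$ along a fiber gives a hyperbolic block $\Sigma\times[0,1]$. Fix metrics on $H$ and on its exterior that match the two ends of the block smoothly, and insert a chain of $L$ blocks between them. Since the monodromy extends to $H$, the result is again $\R^3$. We obtain metrics $g_L$ on $\R^3$, independent of $L$ outside a fixed ball $B^3$, each made of $L$ blocks and two fixed pieces.

Let $Z=Y\times\Sigma\times S^{n-8}$, where $\Sigma$ is hyperbolic and the last factor is omitted if $n=8$. The manifold $Y$ embeds in $\R^5$ \cite{Hi}, necessarily with trivial normal bundle, and the other factors are hypersurfaces. So $\R^3\times Z$ embeds as an open subset of $\R^n$.

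Scale the blocks, $Y$ and $\Sigma$ to have Ricci curvature $-7$. By Lemma \ref{l:prod} with $m=8$, the product of a block with $Z$ has
$$Q=2^{k-1}(k-1)!\prod_{j=0}^{k-1}(2k-9-2j).$$
Exactly four factors are negative, so $Q>0$. Extend $g_L+g_Z$ from $B^3\times Z$ to a metric on $\R^n$ which is Euclidean at infinity, in a way that does not depend on $L$. The total $Q$-curvature is then an increasing affine function of $L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:model} for $n=2k$]
With $h$ as in Lemma \ref{l:crit}, put $h_t=(1-t)g_E+th$. These metrics define conformal classes on $S^n=\R^n\cup\{\infty\}$. The conformally invariant maps $v\mapsto(P_{h_t}v)\,dV_{h_t}$ form an analytic family of Fredholm operators from $H^k(S^n)/\R$ to its dual. The operator is invertible for $t=0$, hence for all but finitely many $t\in[0,1]$. Replacing $h$ by $h_t$ with $t$ close to $1$, we may assume that it is invertible for $h$.

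Choose $F\in C_c^\infty(\R^n)$ with $F\geq0$ and $\int F\,dV_h=\int Q_h\,dV_h$, such that $F>0$ on a closed ball outside which $h=g_E$. Then $P_hv_0=F-Q_h$ has a solution $v_0\in C^\infty(S^n)$ with $v_0(\infty)=0$. It is $O^*(|x|^{-1})$, so Lemma \ref{l:norm} applies.
\end{proof}

\section{Raising and Lowering the Curvature}

In this section $M$ is closed and connected.

\begin{pro}\label{p:up}
For every metric $g_0$ on $M$ there are metrics $g_i$ with $\min Q_{g_i}\to+\infty$ which have the bounds and convergence properties stated in Theorem \ref{t:1}.
\end{pro}

\begin{proof}
Fix a model $(h,v)$. We choose $L$ large, then $N$ large, then $\rho$ small. Below, $c$ and $C$ depend only on the model, and $o(1)$ refers to $\rho\to0$.

Let $\hat g=\rho^{-2}g_0$, and let $\{p_i\}$ be a maximal $N$-separated set for $\hat g$. Let $x_i$ be normal coordinates at $p_i$. On $\{|x_i|\leq3LN\}$ we have $\hat g=g_E+o(1)$ in $C^{2k}$, uniformly in $i$. Take a cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
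$$g'=\hat g+\sum_ix_i^*(h-g_E),\qquad v_i=\chi\Big(\frac{|x_i|}{LN}\Big)v(x_i),\qquad w=\sum_iv_i .$$

Let $y\in M$, and let $p_j$ be a nearest point of the set. Then $y$ is within distance $N$ of $p_j$, and at distance at least $N/2$ from the other $p_i$. It lies in the support of at most $CL^n$ of the $v_i$. So $w-v_j$ and its derivatives up to order $2k$ are $O(L^nN^{-\mu})$ at $y$. In particular, for large $N$, the function $w$ is admissible and $c\leq E(w)\leq C$.

If $|x_j(y)|\leq1$, then $g'=h+o(1)$ near $y$. Hence at $y$
$$P_{g'}w+Q_{g'}\geq c-CL^nN^{-\mu}-o(1).$$
If $|x_j(y)|\geq1$, then $g'=\hat g$ near $y$, and we use \eqref{e:mu}. Up to $o(1)$, the term $v_j$ contributes at least $cN^{-n-1/2}$, the other terms with $|x_i(y)|\leq LN$ contribute positively, and each remaining term is $O((LN)^{-n-1/2})$. Hence at $y$
$$P_{g'}w+Q_{g'}\geq(c-CL^{-1/2})N^{-n-1/2}-o(1).$$
With our order of choices, \eqref{e:conf} shows that $g=\rho^2E(w)^2g'$ satisfies
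$$Q_g\geq cN^{-n-1/2}\rho^{-2k},\qquad C^{-1}g_0\leq g\leq Cg_0 .$$

It remains to compare $g$ with $g_0$. Given $\eta>0$, choose $R\geq1$ with $|v|\leq\eta$ for $|x|\geq R$. For large $N$ we have $|g-g_0|_{g_0}\leq C\eta$ outside the balls $\{|x_i|\leq R\}$. These balls fill at most a fraction $C(R/N)^n$ of the volume, which gives the convergence in $L^p$.

A minimizing geodesic of length $l$, for either metric, meets at most $1+Cl/(N\rho)$ of the balls. It has length at most $CR\rho$ in each of them. Its length for the other metric is therefore at most $(1+C\eta+CR/N)\,l+CR\rho$. This gives the convergence of the distances.
\end{proof}

To lower the curvature we use the following lemma, which is proved in the Appendix.

\begin{lem}\label{l:osc}
There is $\beta=\beta(n,k)>0$ with the following property. Let $U_i$ be finitely many open subsets of $(M,g)$. Let $\psi_i\in C^\infty(U_i)$ satisfy $d\psi_i\neq0$, and $d\psi_i\neq\pm d\psi_j$ at every point of $U_i\cap U_j$ for $i\neq j$. Let $T_i$ be smooth trace-free symmetric tensors with compact support in $U_i$, such that $T_i(\nabla\psi_i,\cdot)=0$. Set
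\begin{equation}\label{e:osc}
g_\e=g+\e^k\sum_i\cos(\psi_i/\e)\,T_i,\qquad V=\beta\sum_i|d\psi_i|^{2k}|T_i|^2 .
\end{equation}
Then, as $\e\to0$, for every $\varphi\in C^\infty(M)$,
$$Q_{g_\e}dV_{g_\e}\to(Q_g-V)\,dV_g,\qquad(P_{g_\e}\varphi)\,dV_{g_\e}\to(P_g\varphi-\a V\varphi)\,dV_g$$
in $H^{-k}$. The convergence is uniform when the $T_i$ have supports in fixed compact sets and range over a bounded subset of $C^\infty$.
\end{lem}

\begin{pro}\label{p:down}
Suppose that $Q_g-f=\theta^2$, with $f,\theta\in C^\infty(M)$. Assume that no function $\zeta\not\equiv0$ satisfies both
\begin{equation}\label{e:nd}
\theta\zeta=0\qquad\mbox{and}\qquad P_g\zeta=(\a+2k)f\zeta .
\end{equation}
Then there are smooth metrics $g_i$, equal to $g$ where $\theta=0$, and smooth admissible functions $v_i$, such that $g_i\to g$ in $C^{k-1}$, $v_i\to0$ uniformly, and $E(v_i)^2g_i$ has $Q$-curvature $f$.
\end{pro}

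\begin{proof}
Let $\mathcal L=P_g-\a\theta^2-(\a+2k)f$, and let $\Pi$ be the $L^2$ projection on its finite dimensional kernel. We compensate for this kernel by adjusting the amplitude of the oscillations.

Cover $M$ by finitely many small coordinate balls $U_i$. Let $\psi_i$ be a multiple of a coordinate function on $U_i$, chosen so that the ranges of the $|d\psi_i|$ are disjoint. Take $\chi_i\in C_c^\infty(U_i)$ with $\sum\chi_i^2=1$, and orthonormal one-forms $e_i,e_i'$ on $U_i$ orthogonal to $d\psi_i$. For $v$ in a small closed ball $\mathcal B$ around $0$ in $C^0(M)$, put
$$T_i=\frac{\chi_i\,\theta\sqrt{1+\Pi v}}{\sqrt{2\beta}\,|d\psi_i|^k}\,(e_i\otimes e_i-e_i'\otimes e_i').$$
Let $g_\e=g_\e[v]$ be given by \eqref{e:osc}. Then $V=\theta^2(1+\Pi v)$. The metrics $g_\e$ are bounded in $C^k$ and tend to $g$ in $C^{k-1}$, uniformly in $v$.

By (P1) and integration by parts, $\int\varphi P_{g_\e}u\,dV_{g_\e}$ and $\int\varphi\,Q_{g_\e}dV_{g_\e}$ can be written locally with at most $k$ derivatives on each factor. Thus $Q_{g_\e}dV_{g_\e}$ is bounded in $W^{-k,p}$, where we fix $p>n$. Likewise $P_{g_\e}$ has divergence form with uniformly bounded coefficients, and its leading coefficients are equicontinuous and uniformly elliptic. We apply G\aa rding's inequality and the $L^p$ estimates for such operators (see \cite{DK}). For a large fixed $\Lambda$, the maps $u\mapsto(P_{g_\e}u+\Lambda u)\,dV_{g_\e}$ are then isomorphisms from $W^{k,p}$ to $W^{-k,p}$, with uniformly bounded inverses.

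Define compact continuous maps $S_\e,S_0:\mathcal B\to C^0(M)$ by
\begin{align*}
(P_{g_\e}+\Lambda)\,S_\e(v)&=\Lambda v+fE(v)^{\a+2k}-Q_{g_\e},\\
(P_g-\a V+\Lambda)\,S_0(v)&=\Lambda v+fE(v)^{\a+2k}-Q_g+V .
\end{align*}
We claim that $S_\e\to S_0$ uniformly on $\mathcal B$. Let $\e_j\to0$ and $v_j\in\mathcal B$. After passing to a subsequence, $\Pi v_j$ converges smoothly, and $\Lambda v_j+fE(v_j)^{\a+2k}$ converges weakly in $L^2$. Also $S_{\e_j}(v_j)$ and $S_0(v_j)$ converge weakly in $W^{k,p}$, hence uniformly. Test both equations with a smooth $\varphi$, move the operator onto $\varphi$, and apply Lemma \ref{l:osc}. The two limits solve the same linear equation, which has only one solution. This proves the claim.

We have $S_0(0)=0$, and $S_0$ is of class $C^1$. A fixed vector $\zeta$ of $S_0'(0)$ satisfies
$$\mathcal L\zeta=\theta^2\,\Pi\zeta .$$
Pairing with $\Pi\zeta$ gives $\theta\,\Pi\zeta=0$. So $\Pi\zeta$ satisfies \eqref{e:nd}, and hence vanishes. Then $\mathcal L\zeta=0$, so that $\zeta=\Pi\zeta=0$.

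It follows that, for each small $r$, the map $I-S_0$ is bounded away from zero on the sphere $\|v\|_\infty=r$, and it has Leray--Schauder degree $\pm1$ on the ball. For small $\e$, the map $S_\e$ therefore has a fixed point $v$ with $\|v\|_\infty<r$. This function is smooth by elliptic regularity. By \eqref{e:conf}, the metric $E(v)^2g_\e[v]$ has $Q$-curvature $f$.
\end{proof}

\section{Proofs of Theorems}

\begin{proof}[Proof of Theorem \ref{t:1}]
Let $g_i$ be given by Proposition \ref{p:up}. For large $i$, the function $\theta=(Q_{g_i}-f)^{1/2}$ is smooth and positive, so \eqref{e:nd} has only the zero solution. Proposition \ref{p:down} gives metrics with $Q$-curvature $f$ that are arbitrarily $C^0$-close to $g_i$. A diagonal sequence has all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
For the first statement take $E(v)^2h$, where $(h,v)$ is a model. For the second take $E(v_0)^2h$, where $(h,v_0)$ is given by Lemma \ref{l:even}.
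\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}]
Let $g_0$ be the round metric and $p=(n+2k)/(n-2k)$. Choose $\chi\in C_c^\infty(B)$, $\chi\not\equiv0$. By (P2), $P_{g_0}$ is invertible and has a positive Green function. The implicit function theorem gives, for small $t>0$, a smooth solution of
$$P_{g_0}w=\a(\chi^2+tKw^p)$$
close to the positive function $\a P_{g_0}^{-1}(\chi^2)$. The metric $g=w^{2/\a}g_0$ satisfies $Q_g-tK=\theta^2$, with $\theta=\chi w^{-p/2}$.

If $\zeta$ satisfies \eqref{e:nd} with $f=tK$, then
$$P_{g_0}(w\zeta)=(\a+2k)\,tKw^{p-1}(w\zeta),$$
which forces $\zeta=0$ when $t$ is small. So Proposition \ref{p:down} applies. The metrics $w^{-2/\a}g_i$ equal $g_0$ outside $B$ and tend to $g_0$ in $C^{k-1}$. They are conformal to the metrics $t^{1/k}E(v_i)^2g_i$, whose $Q$-curvature is $K$.
\end{proof}

\section{Appendix}

We keep the notation of (P3). The $xx$ component of the Einstein equation gives, through order $x^{2k}$,
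\begin{equation}\label{e:ray}
D^2\ell-2D\ell=-\tfrac14|Dg_x|^2_{g_x},\qquad\mbox{while}\qquad\ell_1=-\tfrac12J .
\end{equation}

\subsection{The Effect of Rapid Oscillations}

\begin{proof}[Proof of Lemma \ref{l:osc}]
We first consider the metric $g=g_E+t\cos(y_1)T$ on $\R^n$, where $T$ is constant and trace-free, and $T_{1j}=0$. By the linearized Einstein equation, through order $x^{2k-2}$,
$$g_x=g_E+t\,a(x)\cos(y_1)T+O(t^2),\qquad a''-\frac{n-1}xa'-a=0 .$$
Thus $a=\sum a_jx^{2j}$, with $a_0=1$ and $2j(2j-n)a_j=a_{j-1}$. In particular $(-1)^ja_j>0$ for $j<k$.

Since $J=O(t^2)$, \eqref{e:ray} shows that $\ell_j=O(t^2)$ for all $j\leq k$. It also shows that the mean $\overline{\ell_k}$ over a period satisfies
$$2k(2k-2)\,\overline{\ell_k}=-\frac{t^2|T|^2}2\sum_{j=1}^{k-1}j(k-j)a_ja_{k-j}+O(t^3).$$
The sum has the sign of $(-1)^k$. In (P3) with $v=0$ we have $v_j=O(t^2)$ and $\Theta=2k\ell_k+\D v_{k-1}+O(t^3)$. So the mean of $Q_g\sqrt{\det g}$ is $-\beta t^2|T|^2+O(t^3)$, where
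$$\beta=\frac{4^{k-2}((k-1)!)^2}{k-1}\sum_{j=1}^{k-1}j(k-j)|a_ja_{k-j}|>0 .$$
By rotation and scaling, a phase $\xi\cdot y$ gives the mean $-\beta t^2|\xi|^{2k}|T|^2+O(t^3)$.

We now treat the general case. Put $H=g_\e-g$, so that $\partial^jH=O(\e^{k-j})$. In a chart, expand $Q_{g_\e}\sqrt{\det g_\e}$ in $H$ and its derivatives. By (P1), the remainder after the quadratic terms is $O(\e^k)$.

Consider the linear term. Its principal symbol is linear in $T$ and invariant under the orthogonal group. It is therefore a combination of $|\xi|^{2k}{\rm tr}\,T$ and $|\xi|^{2k-2}T(\xi,\xi)$, and it vanishes at $(\xi,T)=(d\psi_i,T_i)$. What is left is a sum of terms $\e^{-j}b\,e^{\pm\sqrt{-1}\psi_i/\e}$, with $j\leq k-1$ and $b$ smooth. After $k$ integrations by parts, these are $O(\e)$ in $H^{-k}$.

The quadratic term is bounded in $L^\infty$, so it suffices to find its weak limit. Up to $O(\e)$, all $2k$ derivatives fall on the two cosines, and the coefficients depend only on the value of $g$ at the point. Products with $i\neq j$ tend weakly to zero, because $d(\psi_i\pm\psi_j)\neq0$. Products with $i=j$ tend weakly to the mean computed above. This proves the first assertion.

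For the second assertion we may assume, by linearity, that $\varphi$ is admissible. The metric $E(\varphi)^2g_\e$ is of the form \eqref{e:osc}, with $g$ replaced by $E(\varphi)^2g$ and $V$ by $E(\varphi)^{-2k}V$. By the first assertion and \eqref{e:conf},
$$(P_{g_\e}\varphi+Q_{g_\e})\,dV_{g_\e}\to\big(P_g\varphi+Q_g-(1+\a\varphi)V\big)\,dV_g .$$
Subtracting the first assertion gives the result. All the estimates involve only finitely many derivatives of the $T_i$, which gives the uniformity.
\end{proof}

\subsection{The Sixth Order $Q$-Curvature of $S^3\times\R^3$}

Let $n=6$ and $k=3$. Write $g_x=e^{\ell/3+\omega}g_{S^3}+e^{\ell/3-\omega}g_E$, with $\omega=\sum_{j\geq1}\omega_jx^{2j}$. The difference of the two tangential Einstein equations, and \eqref{e:ray}, read
$$D^2\omega-6D\omega+D\omega\,D\ell=2x^2e^{-\ell/3-\omega},\qquad D^2\ell-2D\ell=-\tfrac16(D\ell)^2-\tfrac32(D\omega)^2 .$$
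Since $J=3/5$, we find successively
$$\ell_1=-\frac3{10},\quad\omega_1=-\frac14,\quad\ell_2=-\frac{87}{1600},\quad\omega_2=-\frac1{20},\quad\ell_3=-\frac{229}{16000}.$$
In (P3) with $v=0$, the function $G$ depends only on $x$, and the equation becomes
$$D\big(x^{-6}e^\ell(1+DG)\big)=e^\ell\big(\Theta-6x^{-6}\big)+o(1).$$
The left side has no constant term. Therefore
$$\Theta=6\Big(\ell_3+\ell_1\ell_2+\frac{\ell_1^3}6\Big)=-\frac3{200},\qquad Q=-64\,\Theta=\frac{24}{25}.$$

\end{document}
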